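\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title{Sharp minimax bounds for Gaussian location mixtures\\ under general tail conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds for estimating Gaussian location mixtures on $\rr^d$. For every mixture density $f$, with no condition on its mixing measure, the nonparametric maximum likelihood estimator has squared Hellinger risk at most a constant multiple of $n^{-1}\iint\min\{1,nf(x)e^{-|\xi|^2}\}\,dx\,d\xi$. This quantity is also a local minimax lower bound. We deduce that the minimax rate under a bounded $p$th moment is $n^{-p/(p+d)}$, with no logarithmic factor, and we find the rate under every tail bound that is at least as heavy as a Gaussian one. A further argument gives the rate $n^{-1}(\log n/\log\log n)^d$ under bounded support. The unconstrained maximum likelihood estimator attains all of these rates. For the squared $L^2$ loss we obtain the exact asymptotic minimax constant.
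\end{abstract}

\section{Introduction}

Write $\phi_s$ for the $N(0,sI_d)$ density and put $\phi=\phi_1$. A Gaussian location mixture on $\rr^d$ is a density
\[
f_G(x)=(\phi*G)(x)=\int\phi(x-u)\,dG(u),
\]
where the mixing measure $G$ is a probability measure. We write $\FF_d$ for the set of all such densities, and $\FF_\GG$ for those with $G$ in a given class $\GG$. The problem is to estimate $f\in\FF_d$ from independent observations $X_1,\dots,X_n\sim f$, where $n\ge3$. We use the losses
\[
L^2(f,g)=\int(f-g)^2,\qquad h^2(f,g)=\int\big(\sqrt f-\sqrt g\big)^2 .
\]
The minimax risk over $\FF$ is $R_n(\FF,h^2)=\inf_{\tilde f}\sup_{f\in\FF}\E_fh^2(\tilde f,f)$, and likewise for $L^2$.

For the first loss, Kim and Guntuboyina \cite{KG} showed that $R_n(\FF_d,L^2)$ has order $(\log n)^{d/2}/n$, extending the univariate results of \cite{Ibr,Kim}. Theorem \ref{thm:l2} supplies the exact constant.

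Our main subject is the Hellinger loss, for which the rate depends on the tails of $G$. Three standard classes are:
\begin{enumerate}
\item $\GG_1(\alpha,\Gamma)$, defined by $G\{|u|>t\}\le\Gamma\exp(-t^\alpha/\Gamma)$ for all $t>0$. The case $\alpha=2$ is the sub-Gaussian class.
\item $\GG_2(p,K)$, defined by $\int|u|^p\,dG(u)\le K^p$.
\item $\GG_3(R)$, defined by $G\{|u|\le R\}=1$.
\end{enumerate}
The usual estimator is the nonparametric maximum likelihood estimator (NPMLE) $\hat f_n$. By this we mean any measurable choice of a maximizer of $\sum_i\log g(X_i)$ over all $g\in\FF_d$; see \cite{WL} for its existence. It was analysed in \cite{GvdV,Zhang} for $d=1$, and by Saha and Guntuboyina \cite{SG} for general $d$. The upper bounds of \cite{SG} and the lower bounds of \cite{KG} place the sub-Gaussian rate between $(\log n)^d/n$ and $(\log n)^{d+1}/n$, and they give
\begin{equation}\label{old}
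c\,n^{-\frac p{p+d}}(\log n)^{-\frac{3d}2}\le R_n(\FF_{\GG_2(p,K)},h^2)\le C\,n^{-\frac p{p+d}}(\log n)^{\frac{2d+2p+dp}{2p+2d}} .
\end{equation}

Later work has concentrated on light tails. Jia, Polyanskiy and Wu \cite{JPW} expressed the rate under bounded support through local entropy. For $d=1$, Chen and Wu \cite{CW} showed that this rate is $\log n/(n\log\log n)$, matching a lower bound of \cite{PW}. Still for $d=1$, Hundrieser and Manole \cite{HM} proved that it is attained by the NPMLE constrained to a compact interval, and that $\hat f_n$ attains $(\log n)/n$ in the sub-Gaussian case. Wang and Li \cite{WL} then obtained the sub-Gaussian rate $(\log n)^d/n$ for $\hat f_n$ in all dimensions. We know of no improvement of \eqref{old}, and of no sharp rate for tails heavier than Gaussian.

We prove that the minimax rates are the following in every dimension, and that $\hat f_n$ attains each of them.
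\[
\begin{array}{l|l}
\text{class}&\text{rate in }h^2\\ \hline
\GG_2(p,K),\ p>0&n^{-p/(p+d)}\\
\GG_1(\alpha,\Gamma),\ 0<\alpha\le2&n^{-1}(\log n)^{d/\alpha+d/2}\\
\GG_1(\alpha,\Gamma),\ \alpha>2,\quad\text{and}\quad\GG_3(R)&n^{-1}(\log n/\log\log n)^d
\end{array}
\]
In particular, both logarithms in \eqref{old} can be removed. The case $\alpha=2$ is the theorem of \cite{HM,WL}.

The first two rows come from a result that assumes nothing about $G$. Define the \emph{effective dimension} of $f$ by
\begin{equation}\label{D}
D_n(f)=\int_{\rr^d}\int_{\rr^d}\min\big\{1,\,nf(x)e^{-|\xi|^2}\big\}\,d\xi\,dx .
\end{equation}
Informally, there are $nf(x)$ observations per unit volume near $x$, and the noise damps the power at frequency $\xi$ by $e^{-|\xi|^2}$. So $D_n(f)$ measures the set of pairs $(x,\xi)$ at which $G$ can be detected. We show that the risk of $\hat f_n$ at $f$ is at most a constant multiple of $D_n(f)/n$, and we prove a matching local minimax lower bound for every $G$.

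Section \ref{sec:main} states the results and describes the ideas behind them. Section \ref{sec:proofs} contains the proofs, beginning with the tools that they share.

\section{Main Results}\label{sec:main}

We write $a\asymp b$ if $a/b$ lies between two positive constants. These constants, and those denoted by $c$ and $C$, depend only on $d$ unless we say otherwise. The volume of the unit ball is $v_d$. We begin with the $L^2$ loss.

\begin{theorem}\label{thm:l2}
As $n\to\infty$,
\[
R_n(\FF_d,L^2)=(1+o(1))\,\frac{v_d}{(2\pi)^d}\,\frac{(\log n)^{d/2}}n .
\]
\end{theorem}

The upper bound uses a spherical frequency cutoff in place of the cubical one in \cite{KG}. The lower bound applies the van Trees inequality near a wide flat density, as is done for smoothness classes in \cite{Sch}. Here the perturbations must also keep the mixing measure nonnegative.

The next two theorems are our main results.

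\begin{theorem}\label{thm:upper}
For every $f\in\FF_d$ and every $r\ge CD_n(f)$,
\[
\PP_f\{nh^2(\hat f_n,f)>r\}\le e^{-r/512}.
\]
Consequently $\E_fh^2(\hat f_n,f)\le CD_n(f)/n$.
\end{theorem}

The proofs in \cite{HM,WL} rest on sharp local bracketing entropy bounds. We use instead the concavity of the likelihood, which lets us bound the relevant empirical process by one comparison of volumes (Lemma \ref{lem:convex}). The reduction to a bounded process is standard for convex models \cite{vdG,KKG}. The device of shrinking a convex body towards its best point comes from the analysis of universal portfolios by Blum and Kalai \cite{BK}. Sharp local Hellinger covering bounds for convex models appear in \cite{CLMQZ,CW}.

For $s>0$, let $\NN_s(G)$ be the set of probability measures with a density between $\frac12\phi_s*G$ and $\frac32\phi_s*G$. Write $\hat R_n(\FF)=\sup_{f\in\FF}\E_fh^2(\hat f_n,f)$ for the maximal risk of the NPMLE, so that $R_n(\FF,h^2)\le\hat R_n(\FF)$.

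\begin{theorem}\label{thm:local}
For every probability measure $G$ on $\rr^d$ and every $s>0$,
\[
R_n(\FF_{\NN_s(G)},h^2)\asymp\hat R_n(\FF_{\NN_s(G)})\asymp\frac{D_n(f_G)}n ,
\]
with constants depending only on $d$ and $s$.
\end{theorem}

As in \cite{Kim,KG}, the lower bound applies Assouad's method to additive perturbations of a mixing density. We place the perturbations in disjoint balls whose radii are adapted to $G$.

These theorems reduce minimax problems to the evaluation of \eqref{D}. For a nonincreasing function $T:[0,\infty)\to[0,1]$, let $\GG(T)$ consist of all $G$ with $G\{|u|>t\}\le T(t)$ for every $t$.

\begin{theorem}\label{thm:tail}
Suppose that $T(t)\ge\min(1,e^{1-t^2})$ for all $t$, and put $t_n=\sup\{t:nT(t)\ge t^d\}$. Then
\[
R_n(\FF_{\GG(T)},h^2)\asymp\hat R_n(\FF_{\GG(T)})\asymp\frac1n\int_0^{t_n}\Big(\log\frac{enT(t)}{t_n^d}\Big)^{d/2}t^{d-1}\,dt .
\]
\end{theorem}

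No regularity is required of $T$, and the constants do not depend on it. For the moment class we also obtain the dependence on $K$.

\begin{theorem}\label{thm:moment}
Let $p>0$ and $K\ge K_0>0$. With constants depending only on $d$, $p$ and $K_0$,
\[
R_n(\FF_{\GG_2(p,K)},h^2)\asymp\hat R_n(\FF_{\GG_2(p,K)})\asymp\min\Big\{1,\Big(\frac{K^d}n\Big)^{p/(p+d)}\Big\}.
\]
\end{theorem}

The smoothing in Theorem \ref{thm:local} gives the mixing measure tails that are at least Gaussian. For lighter tails the NPMLE does better than Theorem \ref{thm:upper} predicts, without being given a bound on the support.

\begin{theorem}\label{thm:light}
Let $1\le R\le\sqrt{\log n}$ and $m=\log n/\log(eR^{-2}\log n)$. Then
\[
R_n(\FF_{\GG_3(R)},h^2)\asymp\hat R_n(\FF_{\GG_3(R)})\asymp\frac{m^d}n .
\]
Moreover, $\E_{f_G}h^2(\hat f_n,f_G)\le Cm^d/n$ whenever $G\{|u|>R\}\le1/n$.
\end{theorem}

The difficulty is that the fitted mixing measure may have atoms at distance of order $\sqrt{\log n}$ from the origin. We control their mass through finite differences of $\hat f_n/\phi$ of high even order, to which every atom contributes with the same sign.

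\begin{corollary}\label{cor:weibull}
Fix $\alpha>0$ and $\Gamma\ge2$. As $n\to\infty$, both $R_n(\FF_{\GG_1(\alpha,\Gamma)},h^2)$ and $\hat R_n(\FF_{\GG_1(\alpha,\Gamma)})$ have order $n^{-1}(\log n)^{d/\alpha+d/2}$ if $\alpha\le2$, and order $n^{-1}(\log n/\log\log n)^d$ if $\alpha>2$.
\end{corollary}

We do not determine the leading constants for the Hellinger loss, nor the rate for every irregular tail function that falls below the bound in Theorem \ref{thm:tail}.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

Throughout, $Z\sim N(0,I_d)$, $L=\log n$, and $B(x,r)$ is an open ball. Put $\psi(y)=\int\min(1,ye^{-|\xi|^2})\,d\xi$, so that $D_n(g)=\int\psi(ng)$; we use this notation for any $g\ge0$. The function $\psi$ is increasing and concave with $\psi(0)=0$. Hence it is subadditive, and $\psi(ay)\le a\psi(y)$ for $a\ge1$. Also
\[
\min(1,y)\le\psi(y)\le\pi^{d/2}y,\qquad \psi(y)\asymp\min(1,y)(1+\log_+y)^{d/2}.
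\]
In particular $D_n(f)\ge1$ for $f\in\FF_d$, because $f\le1$. Jensen's inequality gives
\begin{equation}\label{jensen}
D_n(\phi_s*g)\ge D_n(g).
\end{equation}

\paragraph{Polynomials.}
Let $\mathcal P_q$ be the $q^d$-dimensional space of real polynomials of degree less than $q$ in each variable, and let $e_q(y)=\sum_{i<q}y^i/i!$. For $y,z\in\rr^d$,
\begin{equation}\label{taylor}
|e^{z\cdot y}-e_q(z\cdot y)|\le\sum_{i\ge q}\frac{(|z||y|)^i}{i!}\le2^{-q}e^{2|z||y|}\le2^{-q}e^{4|y|^2+|z|^2/4}.
\end{equation}
The $i$th Legendre polynomial has mean square $1/(2i+1)$ on $[-1,1]$. It is bounded by $1$ there, and by $(1+2|z|)^i$ at $z\in\mathbb C$. Expanding in this basis shows that if $\Pi\in\mathcal P_q$, $U$ is uniform on $Q=[-b,b]^d$ and $z\in\mathbb C^d$, then
\begin{equation}\label{legendre}
\sup_Q|\Pi|\le q^{2d}\,\E|\Pi(U)|,\qquad
|\Pi(z)|\le q^d\big(\E\Pi(U)^2\big)^{1/2}\prod_{i=1}^d(1+2|z_i|/b)^q .
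\end{equation}

\paragraph{Sine series.}
For $Q=[0,b]^d$, let $\mathcal S(Q,\lambda)$ consist of the functions with integral zero in the span of
\[
\one_Q(u)\prod_{i=1}^d\sin(\pi k_iu_i/b),\qquad k\in\{1,2,\dots\}^d,\quad \pi^2|k|^2/b^2\le\lambda .
\]
For other cubes we define it by translation. There are at most $(b\sqrt\lambda/\pi)^d$ such $k$, and
\begin{equation}\label{weyl}
\dim\mathcal S(Q,\lambda)=(1+o(1))\,v_d\big(b\sqrt\lambda/2\pi\big)^d\qquad\text{as }b\sqrt\lambda\to\infty .
\end{equation}
Every $\eta\in\mathcal S(Q,\lambda)$ satisfies
\begin{equation}\label{sine}
\|\eta\|_\infty^2\le\lambda^{d/2}\|\eta\|_2^2,\qquad\|\phi*\eta\|_2^2\ge e^{-\lambda}\|\eta\|_2^2 .
\end{equation}
The first bound is the Cauchy--Schwarz inequality. For the second, note that $\eta$ is Lipschitz on $\rr^d$ with $\|\nabla\eta\|_2^2\le\lambda\|\eta\|_2^2$. Then use Plancherel's theorem, and apply Jensen's inequality to the factor $e^{-|\xi|^2}$.

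Next suppose that $\eta$ vanishes off $Q$, that $\rho\ge0$ is positive on $Q$, and that the set $E$ is at distance at least $t$ from $Q$. Since $(\phi*\eta)^2\le(\phi*\rho)\,(\phi*(\eta^2/\rho))$,
\begin{equation}\label{leak}
\int_E\frac{(\phi*\eta)^2}{\phi*\rho}\le\PP\{|Z|\ge t\}\int_Q\frac{\eta^2}\rho .
\end{equation}
The choice $\rho\equiv1$ is allowed here.

\paragraph{Assouad's lemma.}
We need a version for nearly orthogonal perturbations.

\begin{lemma}\label{lem:assouad}
Let $\rho$ be a probability density, $f_0=\phi*\rho$ and $\|w\|_0^2=\int w^2/f_0$. Let $\eta_1,\dots,\eta_N$ have integral zero and satisfy $|\sum_i\tau_i\eta_i|\le\rho/2$ for all $\tau\in\{\pm1\}^N$. Put $w_i=\phi*\eta_i$. Suppose that $\bar w_1,\dots,\bar w_N$ are orthogonal for $\|\cdot\|_0$, with
\[
\|\bar w_i\|_0^2\le\frac1{64n},\qquad\|w_i-\bar w_i\|_0^2\le\frac1{64}\|\bar w_i\|_0^2 .
\]
Then the mixtures $f_\tau=f_0+\sum_i\tau_iw_i$ satisfy $R_n(\{f_\tau\},h^2)\ge\frac1{48}\sum_i\|\bar w_i\|_0^2$.
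\end{lemma}

\begin{proof}
Let $S=\sum_i\|\bar w_i\|_0^2$ and let $\tau$ be uniform. Each $f_\tau$ lies between $f_0/2$ and $3f_0/2$. Clipping an estimator $\tilde f$ to this range does not increase its loss, and then $h^2(\tilde f,f_\tau)\ge\|\tilde f-f_\tau\|_0^2/6$.

If $\tau$ and $\tau'$ differ only at $i$, the $\chi^2$-divergence between $f_\tau$ and $f_{\tau'}$ is at most $8\|w_i\|_0^2\le1/(2n)$. By Pinsker's inequality, any estimator of $\tau_i$ therefore errs with probability at least $1/4$. Apply this to the sign of the coefficient of $\tilde f-f_0$ along $\bar w_i$. Bessel's inequality gives $\E\|\tilde f-f_0-\sum_i\tau_i\bar w_i\|_0^2\ge S/4$. Independence of the signs gives $\E\|\sum_i\tau_i(w_i-\bar w_i)\|_0^2\le S/64$. Hence $\E\|\tilde f-f_\tau\|_0^2\ge(\frac12-\frac18)^2S\ge S/8$.
\end{proof}

\paragraph{A covering lemma.}
The following variant of Vitali's selection procedure is used for both the upper and the lower bound.

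\begin{lemma}\label{lem:cover}
Let $\rho=\phi_s*G$, $M\ge1$ and $0<\delta\le1$. There is a finite or infinite sequence of points $x_j$ with the following properties, where $\rho_j=\rho(x_j)$ and $\ell_j=(1+\log_+(n\rho_j))^{1/2}$.
\begin{enumerate}
\item[(a)] The balls $B(x_j,M\ell_j)$ are disjoint.
\item[(b)] $\rho(x)\le\rho_j\exp(\delta\ell_j^2+2\delta|x-x_j|^2)$ for all $x$ and $j$.
\item[(c)] If $n\rho(x)\ge1$, then $\rho(x)\le\rho_j$ and $|x-x_j|\le(2M+1/\delta)\ell_j$ for some $j$.
\item[(d)] $\sum_j\ell_j^{2d}\min(1,n\rho_j)\asymp D_n(\rho)$, with constants depending only on $d,s,M,\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(y)=y^2-1$ for $y\ge1$ and $F(y)=2(y-1)$ for $y\le1$. Define $\Lambda$ by $n\rho=e^{F(\Lambda)}$, so that $\ell_j=\max(1,\Lambda(x_j))$. The function $\Lambda$ is continuous and tends to $-\infty$ at infinity. Consider the closed set
\[
\mathcal C=\{y:\Lambda(x)\le\Lambda(y)+\delta|x-y|\text{ for all }x\}.
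\]
Given $x$, let $y$ maximize $\Lambda(y)-\delta|x-y|$. Then $\Lambda(x)\le\Lambda(y)-\delta|x-y|$, and $y\in\mathcal C$ by the triangle inequality.

Choose $x_j$ to maximize $\Lambda$ on $\mathcal C\setminus\bigcup_{i<j}B(x_i,2M\ell_i)$, and stop if this set is empty. The $\ell_j$ are nonincreasing, which gives (a). Part (b) follows from $x_j\in\mathcal C$ and the inequality $F(y+t)-F(y)\le2t\max(1,y)+t^2$ for $t\ge0$.

If the sequence is infinite, then $\Lambda(x_j)\to-\infty$ by (a). So every $y\in\mathcal C$ is removed at some first step $j$, and then $\Lambda(y)\le\Lambda(x_j)$ and $|y-x_j|<2M\ell_j$. Consequently each $x$ has an index $j$ with
\[
\Lambda(x)\le\Lambda(x_j)-\delta\,(|x-x_j|-2M\ell_j)_+ .
\]
For this $j$ we have $\rho(x)\le\rho_j$. If moreover $|x-x_j|=(2M+1/\delta)\ell_j+t$ with $t>0$, then $n\rho(x)\le\min(1,n\rho_j)e^{-2\delta t}$. This proves (c). Integrating these two bounds gives $D_n(\rho)\le C\sum_j\ell_j^{2d}\min(1,n\rho_j)$.

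For the converse, $\log\rho(x)+|x|^2/(2s)$ is convex, being the logarithm of a Laplace transform. Hence
\begin{equation}\label{half}
\rho(x_j+z)\ge\rho_je^{-|z|^2/(2s)}\qquad\text{whenever }z\cdot\nabla\rho(x_j)\ge0 .
\end{equation}
On half of the ball $B(x_j,\min(1,\sqrt s)\ell_j)$ we thus have $\psi(n\rho)\ge\psi(n\rho_je^{-\ell_j^2/2})\ge c\,\ell_j^d\min(1,n\rho_j)$. These balls are disjoint, so (d) follows.
\end{proof}

\begin{lemma}\label{lem:scale}
For $s,t>0$ we have $D_n(\phi_{s+t}*G)\asymp D_n(\phi_s*G)$, with constants depending only on $d,s,t$.
\end{lemma}

\begin{proof}
One direction is \eqref{jensen}. For the other, let $\rho=\phi_s*G$ and take $M=\delta=1$ in Lemma \ref{lem:cover}. By (c),
\[
n\rho\le\min(1,n\rho)+\sum_{j:\,n\rho_j\ge1}g_j,\qquad g_j(x)=e^{\ell_j^2}\one\{|x-x_j|\le3\ell_j\}.
\]
Convolve with $\phi_t$, apply $\psi$ and integrate, using subadditivity. The first term contributes at most $\pi^{d/2}D_n(\rho)$. The function $\phi_t*g_j$ is at most $e^{\ell_j^2}$, and its integral outside $B(x_j,C\ell_j)$ is at most $1$ if $C=C(d,t)$ is large. So it contributes at most $C\ell_j^{2d}$. Now use (d).
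\end{proof}

\subsection{Proof of Theorem \ref{thm:l2}}

Estimate the characteristic function of $f$ by the empirical one on $\{|\xi|^2\le L\}$ and by zero elsewhere, and invert. The true characteristic function has modulus at most $e^{-|\xi|^2/2}$. By Plancherel's theorem the risk is at most
\[
(2\pi)^{-d}\Big(\frac{v_dL^{d/2}}n+\int_{|\xi|^2>L}e^{-|\xi|^2}d\xi\Big).
\]
The integral is $O(L^{d/2-1}/n)$, which proves the upper bound.

For the lower bound, let $Q=[0,L^3]^d$ and $\lambda=L-\sqrt L$. Let $\rho$ be the uniform density on $[-2L,L^3+2L]^d$, let $\rho_0$ be its height, and put $f_0=\phi*\rho$. By \eqref{weyl}, $N=\dim\mathcal S(Q,\lambda)$ satisfies
\[
N\rho_0=(1+o(1))\,v_d(2\pi)^{-d}L^{d/2}.
\]
Choose a basis $\eta_1,\dots,\eta_N$ of $\mathcal S(Q,\lambda)$ for which the $w_i=\phi*\eta_i$ are orthonormal for $\|\cdot\|_2$. If $|\theta_i|\le n^{-1/2}$ for all $i$, then \eqref{sine} gives
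\[
\Big\|\sum_i\theta_i\eta_i\Big\|_\infty^2\le L^{d/2}Ne^{-\sqrt L}=o(\rho_0^2).
\]
So for large $n$ the function $f_\theta=f_0+\sum_i\theta_iw_i$ lies in $\FF_d$, and $f_\theta=(1+o(1))f_0$ uniformly. Within distance $L$ of $Q$ we have $f_0\ge(1-o(1))\rho_0$. Using \eqref{leak} elsewhere, the Fisher information for $\theta_i$ satisfies
\[
\int\frac{w_i^2}{f_\theta}\le\frac{1+o(1)}{\rho_0}\big(1+e^\lambda\,\PP\{|Z|\ge L\}\big)=\frac{1+o(1)}{\rho_0}.
\]

The van Trees inequality \cite{GL} states that the Bayes mean squared error for a scalar parameter is at least $1/(nI+I_0)$. Here $I$ bounds the Fisher information of one observation, and $I_0$ is that of a $C^1$ prior density vanishing at the ends of the parameter interval. Give the $\theta_i$ independent priors with density $\sqrt n\cos^2(\pi\sqrt n\,\theta_i/2)$ on $[-n^{-1/2},n^{-1/2}]$, so that $I_0=\pi^2n$. Conditioning on the other coordinates, we find that every estimator of $\theta_i$ has Bayes mean squared error at least $(1-o(1))\rho_0/n$. Apply this to $\int(\tilde f-f_0)w_i$. By Bessel's inequality, every estimator $\tilde f$ has Bayes risk at least $(1-o(1))N\rho_0/n$. \qed

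\subsection{Proof of Theorem \ref{thm:upper}}

We first show that it suffices to approximate a Hellinger ball from above by a linear space. The space $W$ in the next lemma is needed only for Theorem \ref{thm:light}.

\begin{lemma}\label{lem:convex}
There is an absolute constant $\epsilon\in(0,1/4)$ with the following property. Let $f\in\FF_d$, let $r\ge1/\epsilon$, and let $A$ be a Borel set with $n\int_{A^c}f\le\epsilon r$. Let $V\subset L^1(A)$ and $W\subset L^2(A,dx/f)$ be finite-dimensional spaces of functions with $\dim V\le\epsilon r$. Suppose that for each $g\in\FF_d$ with $nh^2(g,f)\le r$ there are $v\in V$ and $w\in W$ such that
\begin{equation}\label{approx}
g\le v+w\ \text{ on }A,\qquad n\int_A(v+w-g)\le\epsilon r,\qquad n\,(\dim W)\int_A\frac{w^2}f\le1 .
\end{equation}
Then $\PP_f\{nh^2(\hat f_n,f)>r\}\le e^{-r/512}$.
\end{lemma}

\begin{proof}
Let $P$ be the law with density $f$, and let $P_n$ be the empirical measure. Within a finite-dimensional space we may identify functions that agree almost everywhere, since one null set serves for all of them.

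Let $H(y)=y^2/2$ for $|y|\le1$ and $H(y)=|y|-1/2$ otherwise. This function is convex and $1$-Lipschitz, and $H(y+z)\le2H(y)+2H(z)$. The function $J(y)=y-H(y)$ is concave, nondecreasing, $2$-Lipschitz and at most $1/2$. Also $J^2\le5H$ on $[-1,\infty)$, and $|J|\le1$ on $[-1/2,\infty)$. For $a\in L^1(P)$ put
\[
\nu(a)=n(P_n-P)J(a),\qquad\HH(a)=nPH(a).
\]
We have $H((1-t)y+tz)\ge H(y)+tH'(y)(z-y)$, $yH'(y)\le2H(y)$ and $|zH'(y)|\le H(y)+H(z)$. Hence, for $0<t\le1/2$,
\[
0\le(1-t)H(y)+tH(z)-H((1-t)y+tz)\le2t\big(H(y)+H(z)\big).
\]
Using the left inequality under $P_n$ and the right one under $P$, we see that $\nu$ is nearly concave:
\begin{equation}\label{concave}
\nu((1-t)a+ta')\ge(1-t)\nu(a)+t\nu(a')-2t\big(\HH(a)+\HH(a')\big).
\end{equation}

\emph{Step 1: reduction to an expected supremum.}
For $g\in\FF_d$ let $a_g=(g-f)/(2f)>-1/2$. Then $Pa_g=0$, and
\[
nh^2(g,f)\le nP\min(4a_g^2,2|a_g|)\le8\HH(a_g).
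\]
Differentiating the log-likelihood at $\hat f_n$ in the direction of $f$ gives $P_n(1-f/\hat f_n)\ge0$. Since $1-f/g=2a_g/(1+2a_g)\le2J(a_g)$, we get $P_nJ(a_{\hat f_n})\ge0$. By concavity, $P_nJ(a_g)\ge0$ for every $g$ on the segment from $f$ to $\hat f_n$. If $nh^2(\hat f_n,f)>r$, then some $g$ on this segment has $\HH(a_g)=r/8$, and so $\nu(a_g)\ge r/8$. It therefore suffices to bound $\PP\{S\ge r/8\}$, where
\[
S=\sup\{\nu(a_g):g\in\FF_d,\ \HH(a_g)\le r/8\}.
\]
Bousquet's inequality \cite{Bou} says that if $S$ is the supremum of $n(P_n-P)\varphi$ over a countable class with $|\varphi|\le1$ and $nP\varphi^2\le\Sigma$, then
\[
\PP\{S\ge\E S+y\}\le\exp\Big(-\frac{y^2}{2\Sigma+8\E S+4y/3}\Big).
\]
It applies here with $\Sigma=5r/8$, because $\FF_d$ is separable in the uniform norm. Taking $y=r/16$, we see that the lemma follows from $\E S\le r/16$.

\emph{Step 2: comparison of volumes.}
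Let $\KK\subset L^1(P)$ be a compact convex set of dimension $k$ whose members satisfy $a\ge-1$ and $\HH(a)\le r$. Let $\mu$ be the uniform distribution on $\KK$. For each $a\in\KK$, the subset $(1-t)a+t\KK$ has measure $t^k$. By \eqref{concave} and Jensen's inequality,
\begin{align*}
\int e^{t\nu}d\mu&\ge t^k\int e^{t\nu((1-t)a+ta')}\,d\mu(a')\\
&\ge t^k\exp\Big(t(1-t)\nu(a)+t^2\!\int\nu\,d\mu-4t^2r\Big).
\end{align*}
On the other hand, $e^y\le1+y+y^2$ for $y\le1$, so $\E e^{t\nu(a)}\le e^{5t^2r}$ for each fixed $a\in\KK$. Hence $\E\log\int e^{t\nu}d\mu\le5t^2r$. Also $\E\int\nu\,d\mu=0$. Taking the supremum over $a$, then logarithms and expectations, we obtain
\begin{equation}\label{volume}
\E\sup_\KK\nu\le\frac{9t^2r+k\log(1/t)}{t(1-t)}\le18tr+\frac{2k}{t^2}.
\end{equation}

\emph{Step 3: the approximation errors.}
Let $N=\dim W$, and let $b_1,\dots,b_N$ be an orthonormal basis of $\{\one_Aw/f:w\in W\}$ in $L^2(P)$. Put $\bar b=(\sum_ib_i^2/(nN))^{1/2}$, with $\bar b=0$ if $N=0$. Then $nP\bar b^2\le1$, so $A'=A\cap\{\bar b\le1\}$ satisfies $nP(A'^c)\le2\epsilon r$. Let $\KK$ be the set of all $a$ in the span of $\one_{A'}$ and $\{\one_{A'}v/f:v\in V\}$ with $a\ge-1$ and $\HH(a)\le r$. It is compact and convex, contains $0$, and has dimension at most $2\epsilon r$.

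Let $\HH(a_g)\le r/8$, take $v$ and $w$ from \eqref{approx}, and put
\[
a=\one_{A'}\frac{v+w-f}{2f},\qquad b=\one_{A'}\frac w{2f}.
\]
Then $a\ge\one_{A'}a_g$ and $nP(a-\one_{A'}a_g)\le\epsilon r/2$. The properties of $H$ and $J$ give $\HH(a)\le r/4$ and
\begin{equation}\label{step3a}
\nu(a_g)\le\nu(a)+\epsilon r+n(P_n+P)(A'^c).
\end{equation}
By the Cauchy--Schwarz inequality, $|b|\le\one_{A'}\bar b/2$ and
\[
|n(P_n-P)b|\le Y:=\Big(\frac1{4nN}\sum_i\big(n(P_n-P)(\one_{A'}b_i)\big)^2\Big)^{1/2},\qquad\E Y\le\tfrac12 ,
\]
where $Y=0$ if $N=0$. In particular $|b|\le1/2$ and $\HH(b)\le1/8$. So $a-b\in\KK$, and hence $(1-t)(a-b)\in\KK$. Apply \eqref{concave} with $a'=-(1-t)b/t$, and use $H(y)\le y^2/2$. This gives
\begin{equation}\label{step3b}
(1-t)\nu(a)\le\sup_\KK\nu+Y+\frac{nP_n\bar b^2+2}{8t}+\frac{tr}2 .
\end{equation}
The right side does not depend on $g$. Combining \eqref{volume}--\eqref{step3b} with $\epsilon r\ge1$ yields
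\[
\E S\le37tr+15\epsilon r/t^2 .
\]
This is at most $r/16$ for $t=1/1200$ and $\epsilon=t^2/480$.
\end{proof}

We now prove the theorem. Write $D=D_n(f)$ and $A=\{nf\ge1\}$, so that $n\int_{A^c}f\le D$. Apply Lemma \ref{lem:cover} to $\rho=f$ with $M=\delta=1$, and keep only the indices with $nf(x_j)\ge1$. For these, $\sum_j\ell_j^{2d}\le CD$. By (c), at most $CD$ unit lattice cubes meet $A$. Let $V$ be spanned by the indicators of those cubes and by the functions
\[
e^{-|x-x_j|^2/4},\qquad\phi(x-x_j)\Pi(x-x_j)\quad(\Pi\in\mathcal P_{q_j}),
\]
where $q_j=\lceil C_1\ell_j^2\rceil$ and $C_1=C_1(d)$ is chosen below. Then $\dim V\le CD$.

We claim that for each $u\in\rr^d$ there is $v_u\in V$ with $v_u\ge\phi(\cdot-u)$ on $A$ and
\begin{equation}\label{atom}
\int_A\big(v_u(x)-\phi(x-u)\big)dx\le\frac\epsilon4\,I(u),\qquad\text{where } I(u)=\int\frac{\phi(x-u)}{1+nf(x)}\,dx .
\end{equation}
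Fix $b=b(d)$ so large that $\PP\{|Z|\le b\}\ge1/2$ and, for every $u$,
\[
\sum_Q\ \sup_{x\in Q}\ \phi(x-u)\one\{|x-u|>b\}\le\epsilon/16,
\]
where the sum is over all unit lattice cubes.

Suppose first that the closed ball of radius $b$ about $u$ misses $A$. Then $I(u)\ge1/4$, and we may take $v_u=\sum_Q\one_Q\sup_{Q\cap A}\phi(\cdot-u)$, summed over the cubes that meet $A$.

Otherwise, apply (c) to a maximizer of $f$ on that ball. This gives an index $j$ with $|u-x_j|\le(b+3)\ell_j$ and
\[
I(u)\ge\frac1{2(1+nf(x_j))}\ge\frac12e^{-\ell_j^2}.
\]
Take the least $j$ with these properties. Write $y=u-x_j$ and $z=x-x_j$, and set
\[
v_u(x)=\phi(z)e^{-|y|^2/2}e_{q_j}(z\cdot y)+2^{-q_j}e^{4|y|^2}e^{-|z|^2/4}.
\]
By \eqref{taylor}, $0\le v_u(x)-\phi(x-u)\le2^{1-q_j}e^{4|y|^2}e^{-|z|^2/4}$. So \eqref{atom} holds if $C_1$ is large, and the claim is proved.

The coefficients of $v_u$ are bounded and measurable in $u$. For $g=f_{G'}$ we may therefore define $v=\int v_u\,dG'(u)\in V$, and $v\ge g$ on $A$. Since $g\le2f+2(\sqrt g-\sqrt f)^2$,
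\[
n\int_A(v-g)\le\frac\epsilon4\int\frac{ng}{1+nf}\le\frac\epsilon2\big(D+nh^2(g,f)\big).
\]
Thus Lemma \ref{lem:convex} applies, with $W=\{0\}$, for every $r\ge CD$. The risk bound follows by integrating over $r$, because $D\ge1$. \qed

\subsection{Proof of Theorem \ref{thm:local}}

In this subsection constants may depend on $s$. If $G'\in\NN_s(G)$, then $f_{G'}\le\frac32\phi_{1+s}*G$. So the upper bound follows from Theorem \ref{thm:upper} and Lemma \ref{lem:scale}.

For the lower bound, let $\rho=\phi_s*G$ and $f_0=\phi*\rho$. Take the points $x_j$ of Lemma \ref{lem:cover}, with $M$ and $\delta$ to be chosen, and put $B_j=B(x_j,M\ell_j)$. Let $Q_j\subset B_j$ be an axis-parallel cube of side $\min(1,\sqrt s)\,\ell_j/(2\sqrt d)$ that has a vertex at $x_j$ and lies in $\{u:(u-x_j)\cdot\nabla\rho(x_j)\ge0\}$. By \eqref{half},
\begin{equation}\label{floor}
\rho\ge\rho_je^{-\ell_j^2/8}\qquad\text{on }Q_j .
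\end{equation}

We choose three constants in turn. First let $\lambda_j=\lambda_0+\ell_j^2/8$. By \eqref{weyl}, we can take $\lambda_0$ so large that $N_j=\dim\mathcal S(Q_j,\lambda_j)\asymp\ell_j^{2d}$. Next take $M$ so large that
\[
\PP\{|Z|\ge(M-1)\ell\}\le e^{-\lambda_0-\ell^2}/256\qquad\text{for all }\ell\ge1 .
\]
Finally, by (b), we can take $\delta$ so small that on $B_j$
\[
f_0\le\rho_je^{\delta(1+4M^2)\ell_j^2}\,\E e^{4\delta|Z|^2}\le2\rho_je^{\ell_j^2/8}.
\]

Let $\eta\in\mathcal S(Q_j,\lambda_j)$ and $w=\phi*\eta$. By \eqref{sine}, and by \eqref{leak} with constant weight, $\int_{B_j}w^2\ge\frac12e^{-\lambda_j}\|\eta\|_2^2$. This gives the first of the following bounds, and \eqref{leak} and \eqref{floor} give the second:
\begin{equation}\label{inout}
\int_{B_j}\frac{w^2}{f_0}\ge\frac{e^{-\lambda_0-\ell_j^2/4}}{4\rho_j}\|\eta\|_2^2,\qquad
\int_{B_j^c}\frac{w^2}{f_0}\le\frac{e^{-\lambda_0-7\ell_j^2/8}}{256\rho_j}\|\eta\|_2^2\le\frac1{64}\int_{B_j}\frac{w^2}{f_0}.
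\end{equation}
Let $0<\kappa\le1/64$. Choose a basis $(\eta_{ji})_{i\le N_j}$ of $\mathcal S(Q_j,\lambda_j)$ for which the functions $\bar w_{ji}=\one_{B_j}\,(\phi*\eta_{ji})$ are orthogonal for $\|\cdot\|_0$, with
\[
\|\bar w_{ji}\|_0^2=\frac\kappa n\min(1,n\rho_j)=\kappa\rho_je^{1-\ell_j^2}.
\]
By \eqref{sine} and \eqref{inout}, every signed sum $\eta=\sum_i\pm\eta_{ji}$ satisfies
\[
\|\eta\|_\infty^2\le C\kappa\,\ell_j^{3d}e^{-3\ell_j^2/4}\rho_j^2\le\tfrac14\rho_j^2e^{-\ell_j^2/4},
\]
provided that $\kappa$ is a small enough constant. So $|\eta|\le\rho/2$ by \eqref{floor}. Since the $B_j$ are disjoint, Lemma \ref{lem:assouad} applies to the $\eta_{ji}$ with $j$ in any finite set. The resulting mixing measures lie in $\NN_s(G)$. By (d) and Lemma \ref{lem:scale},
\[
R_n(\FF_{\NN_s(G)},h^2)\ge\frac\kappa{48n}\sum_jN_j\min(1,n\rho_j)\ge\frac{cD_n(f_G)}n .
\]
This completes the proof. \qed

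\subsection{Proof of Theorem \ref{thm:tail}}

Let $I_n$ be the integral in the statement. The definition of $t_n$ gives $nT(t)\ge t_n^d$ for $t<t_n$, and $nT(2t_n)\le(2t_n)^d$. In particular $I_n\ge t_n^d/d$. Fix $b=b(d)\ge2$ such that $\PP\{|Z|>bt/2\}\le e^{-t^2}$ for $t\ge1$.

Let $G\in\GG(T)$ and $X\sim f_G$. Then $\PP\{|X|>bt\}\le2T(t)$ for all $t$. By Jensen's inequality and the monotonicity of $T$,
\[
\int_{bt<|x|\le2bt}\psi(nf_G)\le Ct^d\,\psi\Big(\frac{nT(t)}{t^d}\Big)\le C\int_{t/2}^t\psi\Big(\frac{nT(y)}{y^d}\Big)y^{d-1}dy .
\]
Sum this over $t=2^{-i}t_n$, $i\ge0$, and use that for $y<t_n$
\[
\psi\Big(\frac{nT(y)}{y^d}\Big)\le C\Big(\log\frac{enT(y)}{t_n^d}\Big)^{d/2}+C\Big(\log\frac{t_n}y\Big)^{d/2}.
\]
The remaining region $|x|>2bt_n$ contributes at most $CnT(2t_n)\le Ct_n^d$. Hence $D_n(f_G)\le CI_n$, and Theorem \ref{thm:upper} gives the upper bound.

For the lower bound, let $G$ have an absolutely continuous part with density
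\[
\gamma(u)=\frac{T(2|u|)}{4v_dt_n^d}\,\one\{|u|<t_n/2\},
\]
and put its remaining mass at $0$. Let $s=b^{-2}$. For $G'\in\NN_s(G)$ and $t\ge1$,
\[
G'\{|u|>t\}\le\tfrac32\big(T(t)/4+e^{-t^2}\big)\le T(t).
\]
As $T=1$ on $[0,1]$, this shows that $\NN_s(G)\subset\GG(T)$. By \eqref{jensen}, $D_n(f_G)\ge D_n(\gamma)\ge cI_n$. Now apply Theorem \ref{thm:local}. \qed

\subsection{Proof of Theorem \ref{thm:moment}}

Here constants may depend on $p$ and $K_0$. Choose $C_1\ge1$ so large that $T(t)=\min\{1,(C_1K/t)^p\}$ satisfies the hypothesis of Theorem \ref{thm:tail}. By Markov's inequality, $\GG_2(p,K)\subset\GG(T)$. If $(C_1K)^d\ge n$, the upper bound follows from $h^2\le2$. Otherwise $t_n^{p+d}=n(C_1K)^p$ and $nT(t)/t_n^d\le(t_n/t)^p$. So $I_n\le Ct_n^d$, which is the required upper bound.

For the lower bound, let $t=\min\{n^{1/d},(nK^p)^{1/(p+d)}\}$, so that $t^d/n$ is the claimed rate. Let $G$ spread mass $t^d/n$ uniformly over $B(0,c_1t)$ and put the rest at $0$. Every $G'\in\NN_s(G)$ satisfies
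\[
\int|u|^p\,dG'\le\tfrac32\,2^p\big(c_1^pK^p+s^{p/2}\,\E|Z|^p\big)\le K^p,
\]
provided that $c_1$ and $s$ are small constants. By \eqref{jensen}, $D_n(f_G)\ge ct^d$. Theorem \ref{thm:local} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:light}}

Put $\theta=\log(eL/R^2)$. Then $1\le\theta\le\log(eL)$, $m=L/\theta$ and $R=\sqrt L\,e^{(1-\theta)/2}$.

\paragraph{Upper bound.}
Let $f=f_G$ with $G\{|u|>R\}\le1/n$. Then
\begin{equation}\label{outer}
n\int_{|x|>3\sqrt L}f\le1+n\PP\{|Z|>2\sqrt L\}\le C .
\end{equation}
Since $f\le1$, it follows that $D_n(f)\le CL^d$. So Theorem \ref{thm:upper} suffices when $\theta$ is bounded, and we may assume $\theta\ge\theta_0$ for a large $\theta_0=\theta_0(d)$. The constants $C$ below do not depend on $\theta_0$.

Put $\zeta=L/\theta^2$. By increasing $\theta_0$ we can make each of $L$, $L/\zeta$, $\zeta/\log L$ and $\zeta/(R\sqrt L)$ as large as we wish. In particular,
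\begin{equation}\label{fphi}
\tfrac12e^{-\zeta}\phi(x)\le f(x)\le e^\zeta\phi(x)+1/n\qquad(|x|\le6\sqrt L).
\end{equation}
We shall measure errors against $\sigma=\phi\,e^\Psi$, where
\[
\Psi(x)=\max\Big\{\frac{|x|^2}4-\frac L2,\ \frac{|x|^2}2-L\Big\}.
\]
Note that $\sigma^2\asymp\max(\phi/n,n^{-2})$.

Let $W_0=\phi\,\mathcal P_{q_0}$ with $q_0=\lceil CL\rceil$. Every $g\in\FF_d$ has an approximant $\tilde g\in W_0$ with
\begin{equation}\label{crude}
|g(x)-\tilde g(x)|\le n^{-2}\qquad(|x|\le6\sqrt L).
\end{equation}
To see this, discard the mixing mass on $|u|>8\sqrt L$, and apply \eqref{taylor} to $\phi(x-u)=\phi(x)e^{-|u|^2/2}e^{x\cdot u}$ for the other $u$. The space $W_0$ is too large for our purpose. We now find a smaller space that approximates all $g=f_{G'}$ with $nh^2(g,f)\le L^{d+1}$. Fix such a $g$.

\emph{Step 1: a pointwise bound.}
Let $|x|\le5\sqrt L$, and let $Q$ be the unit cube centred at $x$. On $Q$ the function $\phi$ varies by a factor of at most $e^\zeta$. So \eqref{fphi} gives $\int_Qf\le e^{C\zeta}n\sigma(x)^2$, and
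\[
\int_Q|g-f|\le2h(g,f)\Big(\int_Qf\Big)^{1/2}+h^2(g,f)\le e^{C\zeta}\sigma(x).
\]
Apply the first bound of \eqref{legendre} to the polynomial $(\tilde g-\tilde f)/\phi$ on $Q$, and use \eqref{crude}. This gives
\begin{equation}\label{pointwise}
|g(x)-f(x)|\le e^{C\zeta}\sigma(x)\qquad(|x|\le5\sqrt L).
\end{equation}

\emph{Step 2: finite differences.}
Let $k$ be the even integer in $[2m,2m+2)$, so that $\zeta\le k\le L$. Define
\[
\Delta_{G'}(x)=\int\big(e^{x\cdot u/k}-1\big)^ke^{-|u|^2/2}\,dG'(u)=\sum_{i=0}^k\binom ki(-1)^{k-i}\,\frac g\phi\Big(\frac{ix}k\Big).
\]
The integrand is nonnegative. Let $|x|\le5\sqrt L$. Since $\Psi(tx)\le\Psi(x)-(1-t)|x|^2/4$ for $t\in[0,1]$, the bound \eqref{pointwise} gives
\[
|\Delta_{G'}(x)-\Delta_G(x)|\le e^{\Psi(x)+C\zeta}\big(1+e^{-|x|^2/(4k)}\big)^k .
\]
If $|u|\le R$, then $|e^{x\cdot u/k}-1|\le5\theta e^{(1-\theta)/2}\le e^{-\theta/4}$, so the integrand is at most $e^{-L/2}$. For all other $u$ it is at most $e^{|x|^2/2}$, and these $u$ have $G$-mass at most $e^{-L}$. Thus $\Delta_G(x)\le2e^{\Psi(x)}$, and
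\begin{equation}\label{diff}
\Delta_{G'}(x)\le\exp\big(\Psi(x)+C\zeta+ke^{-|x|^2/(4k)}\big)\qquad(|x|\le5\sqrt L).
\end{equation}

\emph{Step 3: approximation.}
We split $\{|u|\le5\sqrt L\}$ into cells $E$ that do not depend on $g$. For each cell we approximate $\int_E\phi(x-u)\,dG'(u)$ to within $e^{-2\zeta}\sigma(x)$.

The first cell is $E=\{|u|\le\min(3\sqrt k,5\sqrt L)\}$. Apply \eqref{diff} at $\sqrt k$ times each coordinate vector. Using $|e^y-1|\ge e^{-3}|y|$ for $|y|\le3$, and $|u|^k\le d^{k/2}\sum_i|u_i|^k$, we get
\[
\int_E\Big(\frac{|u|}{3\sqrt k}\Big)^kdG'(u)\le e^{Ck-L/2}.
\]
For $u\in E$ and $q\ge k$, the series in \eqref{taylor} gives
\[
|e^{x\cdot u}-e_q(x\cdot u)|\le\Big(\frac{|u|}{3\sqrt k}\Big)^k2^{-q}e^{36k+|x|^2/4}.
\]
So the contribution of $E$ is within $2^{-q}e^{Ck}\sigma$ of a member of $\phi\,\mathcal P_q$. It suffices to take $q=\lceil Ck\rceil$.

Now let $i\ge3$ and $l_i^2=\zeta+ke^{-i^2/4}$, so that $l_i^2\le2k$. Partition the set
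\[
\{i\sqrt k<|u|\le(i+1)\sqrt k\}\cap\{|u|\le5\sqrt L\}
\]
into at most $Ci^{d-1}k^{d/2}l_i^{-d}$ cells $E$, each lying within distance $l_i$ of a point $u_0\in E$. Fix one of them, and let $x_0$ minimize $\Psi(x)-u_0\cdot x$. Then $u_0$ is a subgradient of $\Psi$ at $x_0$. So $x_0=\beta u_0$ with $1\le\beta\le2$, and $\beta=1$ if $|x_0|^2>2L$. In particular $i\sqrt k\le|x_0|\le5\sqrt L$. As $\Psi(x)-|x|^2/4$ is convex, we also have
\begin{equation}\label{strong}
\Psi(x_0+z)\ge\Psi(x_0)+z\cdot u_0+|z|^2/4\qquad\text{for all }z.
\end{equation}
For $u\in E$ we have $|u-u_0|\le|u_0|/2$, so $x_0\cdot u/k\ge i^2/2$ and $(1-e^{-x_0\cdot u/k})^k\ge e^{-2l_i^2}$. Hence \eqref{diff} yields
\begin{equation}\label{mass}
\int_Ee^{x_0\cdot u-|u|^2/2}\,dG'(u)\le\exp\big(\Psi(x_0)+Cl_i^2\big).
\end{equation}
With $z=x-x_0$, write
\[
\phi(x-u)=e^{x_0\cdot u-|u|^2/2}\cdot\phi(x)e^{z\cdot u_0}\cdot e^{z\cdot(u-u_0)},
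\]
and replace the last factor by $e_q(z\cdot(u-u_0))$. After integration over $E$, the result lies in a fixed space of dimension $q^d$. By \eqref{taylor}, \eqref{mass} and \eqref{strong}, the error is at most $2^{-q}e^{Cl_i^2}\sigma(x)$. It suffices to take $q=\lceil Cl_i^2\rceil$.

The sum $V_0$ of all these spaces has dimension at most
\[
Ck^d+C\sum_{3\le i\le5\sqrt{L/k}}i^{d-1}k^{d/2}l_i^d\le C\big(k^d+(L\zeta)^{d/2}\big)\le Cm^d .
\]
The same expression bounds the number of cells. On $|x|\le3\sqrt L$, the mixing mass on $|u|>5\sqrt L$ contributes at most $n^{-2}\le C\sigma/n$ to $g$. Adding the errors and using \eqref{crude}, we obtain $v_0\in V_0$ with
\[
|\tilde g-v_0|\le\big(CL^de^{-2\zeta}+C/n\big)\sigma\le e^{-\zeta}\sigma\qquad\text{on }|x|\le3\sqrt L .
\]

\emph{Step 4: conclusion.}
We apply Lemma \ref{lem:convex} with $A=\{|x|\le3\sqrt L,\ nf(x)\ge1\}$. Let $V$ be spanned by $V_0$ and the constants, and let $W=V_0+W_0$. Take $v=v_0+n^{-2}$ and $w=\tilde g-v_0$.

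By \eqref{outer}, $n\int_{A^c}f\le CL^{d/2}\le Cm^d$. By \eqref{crude}, $0\le v+w-g\le2n^{-2}$ on $A$. By \eqref{fphi}, $\sigma^2\le Ce^\zeta f/n$ on $A$, so
\[
n\,(\dim W)\int_A\frac{w^2}f\le CL^{3d/2}e^{-\zeta}\le1 .
\]
Therefore $\PP_f\{nh^2(\hat f_n,f)>r\}\le e^{-r/512}$ for $Cm^d\le r\le L^{d+1}$. Theorem \ref{thm:upper} gives the same bound for $r\ge L^{d+1}$. Integrating over $r$ proves the upper bound.

\paragraph{Lower bound.}
Let $b=R/\sqrt d$, let $U$ have the uniform density $\rho$ on $Q=[-b,b]^d$, and put $f_0=\phi*\rho$. Let $q=\lceil c_1m\rceil+1$, where $c_1\in(0,1]$ is chosen below. Take $\Pi\in\mathcal P_q$ and put $w=\phi*(\Pi\rho)$.

Let $X=U+Z$ and $Y=X+\mathrm iZ'$, where $U,Z,Z'$ are independent and $Z'\sim N(0,I_d)$. All positive powers of the coordinates of $Z+\mathrm iZ'$ have mean zero, so $\E[\Pi(Y)\mid U]=\Pi(U)$. Also $\E[\Pi(U)\mid X,Z']=w(X)/f_0(X)$. Hence
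\[
\E\Pi(U)^2=\E\Big[\Pi(Y)\frac{w(X)}{f_0(X)}\Big]\le\big(\E|\Pi(Y)|^2\big)^{1/2}\|w\|_0 .
\]
By \eqref{legendre} and the bound $(\E|Z_1|^{2q})^{1/(2q)}\le\sqrt{2q}$,
\[
\E|\Pi(Y)|^2\le q^{2d}\big(3+C\sqrt q/b\big)^{2dq}\,\E\Pi(U)^2 .
\]
Since $\sqrt q/b\le Ce^{\theta/2}$, these two bounds and \eqref{legendre} give
\[
q^{d/2}\sup_Q|\Pi|\le e^{C_1\theta q}\|w\|_0
\]
with $C_1=C_1(d)\ge1$. Take $c_1=1/(4C_1)$. Then $e^{C_1\theta q}\le n^{1/4}(eL)^{2C_1}\le C\sqrt n$.

Choose a basis $\Pi_1,\dots,\Pi_N$ of $\{\Pi\in\mathcal P_q:\E\Pi(U)=0\}$ for which the $w_i=\phi*(\Pi_i\rho)$ are orthogonal for $\|\cdot\|_0$, with $\|w_i\|_0^2=\kappa/n$. Here $N=q^d-1\ge(c_1m)^d$. Every signed sum of the $\Pi_i$ is bounded on $Q$ by $C\sqrt\kappa$, which is at most $1/2$ for a small constant $\kappa\le1/64$. Lemma \ref{lem:assouad}, with $\eta_i=\Pi_i\rho$ and $\bar w_i=w_i$, gives $R_n(\FF_{\GG_3(R)},h^2)\ge cm^d/n$. \qed

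\subsection{Proof of Corollary \ref{cor:weibull}}

For $\alpha\le2$, the function $T(t)=\min(1,\Gamma e^{-t^\alpha/\Gamma})$ satisfies the hypothesis of Theorem \ref{thm:tail}, and $t_n=(1+o(1))(\Gamma L)^{1/\alpha}$. The logarithm in the integrand is at most $1+L$, and it is of order $L$ on $[0,t_n/2]$. So the integral has order $L^{d/\alpha+d/2}$.

For $\alpha>2$, the upper bound is Theorem \ref{thm:light} with $R=(\Gamma\log(\Gamma n))^{1/\alpha}$. The lower bound is the same theorem with $R=1$, since $\GG_3(1)\subset\GG_1(\alpha,\Gamma)$. In both cases $m$ has order $L/\log L$. \qed

\end{document}
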